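\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathcal H}
\newcommand{\e}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem $\mathbf{1'}$}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title[Nodal sets in the interior of Lipschitz domains]{Nodal sets of Dirichlet Laplace eigenfunctions in the interior of Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ and every large $L$ we construct a bounded domain in $\R^n$ with Lipschitz constant $L$ and a sequence of its Dirichlet Laplace eigenfunctions whose zero sets have area at least $\lambda^{cL}$ in every interior ball. The exponent is sharp up to the value of $c$. In $\R^3$ the eigenfunctions can be made to approximate arbitrarily prescribed solutions of the Helmholtz equation. It follows that the Donnelly--Fefferman doubling estimate, the null controllability of the heat equation, and Burq's resolvent bound all fail for Lipschitz boundaries in three dimensions.
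\end{abstract}
\maketitle

\section{Introduction}
Let $u_\lambda$ be a Laplace eigenfunction, $\Delta u_\lambda+\lambda u_\lambda=0$, on a compact Riemannian manifold of dimension $n$, and let $Z(u_\lambda)$ be its zero set. Yau's conjecture \cite{Y} predicts that $\h^{n-1}(Z(u_\lambda))$ is comparable to $\sqrt\lambda$. Donnelly and Fefferman \cite{DF} confirmed it for real analytic metrics. For smooth metrics, Logunov \cite{L1,L2} proved the lower bound and a polynomial upper bound, while the recent preprints \cite{O1,O2} construct metrics for which the sharp upper bound fails.

In this article the metric is Euclidean and only the boundary is rough. Logunov, Malinnikova, Nadirashvili, and Nazarov \cite{LMNN} proved that
\begin{equation}\label{eq:yau}
\h^{n-1}(Z(u_\lambda))\le C\sqrt\lambda
\end{equation}
for the Dirichlet eigenfunctions of a bounded Lipschitz domain with a sufficiently small local Lipschitz constant. Inside a ball $B$ that stays away from the boundary, the equation has constant coefficients, and all that is needed for \eqref{eq:yau} is the Donnelly--Fefferman estimate of the doubling index,
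\begin{equation}\label{eq:dbl}
N(u_\lambda,B):=\log\frac{\int_{2B}u_\lambda^2}{\int_Bu_\lambda^2}\le C\sqrt\lambda .
\end{equation}
One might therefore expect that, whatever happens close to a Lipschitz boundary, \eqref{eq:yau} and \eqref{eq:dbl} survive in the interior. We show that they do not.

\begin{theorem}\label{th:main}
For every $n\ge3$ there are $c,L_0>0$ with the following property. For each $L\ge L_0$ there exist a bounded domain $\Omega\subset\R^n$ with local Lipschitz constant $L$ and $L^2$-normalized Dirichlet eigenfunctions $u_j$ in $\Omega$, with eigenvalues $\lambda_j\to\infty$, such that
\[
\h^{n-1}(Z(u_j)\cap B)\ge\lambda_j^{cL},\qquad
N(u_j,B)\ge\lambda_j^{cL},\qquad
\|u_j\|_{L^2(B)}\le\exp(-\lambda_j^{cL})
\]
for every ball $B$ with $2\overline B\subset\Omega$ and all $j\ge j(B)$.
\end{theorem}

The linear dependence of the exponent on $L$ is the correct one.

\begin{proposition}\label{p:upper}
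Let $\Omega\subset\R^n$ be a bounded domain with local Lipschitz constant $L\ge1$ and let $2\overline B\subset\Omega$. Every normalized Dirichlet eigenfunction satisfies
\[
\h^{n-1}(Z(u_\lambda)\cap B)+N(u_\lambda,B)+\log\frac1{\|u_\lambda\|_{L^2(B)}}\le C(\Omega,B)\,\lambda^{C_nL}.
\]
\end{proposition}

Thus the best exponent in the interior versions of \eqref{eq:yau} and \eqref{eq:dbl} equals $1/2$ for small $L$ and is comparable to $L$ for large $L$. We do not determine the value of $L$ at which it starts to grow.

Theorem \ref{th:main} is a special case of Theorem $1'$ below. That theorem says that, up to a constant factor and a very small error, the eigenfunctions of a Lipschitz domain in $\R^3$ can coincide on compact sets with arbitrary solutions of the Helmholtz equation. The boundary of the domain is $C^\infty$ outside one circle, and the eigenfunctions concentrate near this circle. This has two further consequences.

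\begin{corollary}\label{c:heat}
{\rm(i)} There are a bounded Lipschitz domain $\Omega\subset\R^3$ and a circle $\gamma\subset\partial\Omega$ such that the Dirichlet heat equation in $\Omega$ is not null controllable, in any time, from any open set at positive distance from $\gamma$. The Lebeau--Robbiano spectral inequality fails for all such sets.

{\rm(ii)} For every $a>0$ there is a bounded Lipschitz obstacle in $\R^3$, with connected exterior, whose Dirichlet cut-off resolvent has norm at least $\exp(k^a)$ along a sequence of real frequencies $k\to\infty$.
\end{corollary}

Let us recall what is known in the positive direction. The bound \eqref{eq:yau} was proved for analytic boundaries in \cite{DF1}. The result of \cite{LMNN} was extended to quasiconvex Lipschitz domains by Zhu and Zhuge \cite{ZZ} and to polytopes by Cai and Zhuge \cite{CZ}. The spectral inequality and null controllability in smooth domains go back to Lebeau and Robbiano \cite{LR}. Apraiz, Escauriaza, Wang, and Zhang \cite{AEWZ} established both for locally star-shaped Lipschitz domains; see \cite{Ba} for null controllability in another class of Lipschitz domains. Burq \cite{Bu} proved that the cut-off resolvent of a smooth obstacle is bounded by $e^{Ck}$. Chandler-Wilde and Sadeghi \cite{CS} obtained arbitrarily fast growth for obstacles that are not Lipschitz.

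Our construction attaches to a cylinder a thin circular fin with a flat floor and a slightly grooved ceiling. A whispering gallery mode runs along the rim of the fin, and we force its tail to decay much faster than it normally would. The grooves are oblique. Along them the fin widens, which makes the domain Lipschitz. In the radial direction, however, one face of each groove descends. Used as mirrors, these faces give localized approximate solutions with a large normal derivative at any chosen point of the floor. Once the normal derivative is large, a tiny displacement of the floor acts as a boundary control, and a Carleman estimate shows that such controls remove all the errors.

Several ideas are borrowed. Accelerating the decay of a solution by passing from one wave to another goes back to Pli\'s \cite{P} and Meshkov \cite{M}, who perturb the coefficients of the equation. Random sums of localized waves under a prescribed exponential envelope, and the passage to a limit through simple eigenvalues, are used in \cite{O1}, where the errors are absorbed into the metric. We also use Gaussian beams \cite{R}, the duality between Carleman estimates and solvability \cite{H}, Alinhac's good unknown \cite{A}, and quantitative Runge approximation in the manner of R\"uland and Salo \cite{RS}. On spheres and tori, solutions of the Helmholtz equation are approximated by eigenfunctions at the scale of the wavelength in \cite{EPT}. The new points here are the mirrors and a correction scheme that changes nothing but the boundary.

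Section \ref{s:pre} contains the precise form of the result and the statement of the inductive step, Theorem \ref{th:step}. The fin and the Carleman weight are defined in Section \ref{s:fin}, and the approximate solutions in Section \ref{s:two}. Theorem \ref{th:step} is proved in Section \ref{s:step}, and the results stated above in Section \ref{s:eigen}.

\section{Preliminaries}\label{s:pre}
\subsection{Lipschitz domains and a more precise result}
\begin{definition}
A bounded domain has local Lipschitz constant $L$ if, near each of its boundary points and in suitable orthogonal coordinates, it is the region above the graph of an $L$-Lipschitz function.
\end{definition}

We write points of $\R^3$ as $X=(X_1,X_2,y)$ and use cylindrical coordinates $(\rho,\vartheta,y)$. The outer unit normal is denoted by $\nu$, and eigenfunctions are extended by zero outside their domains. Put
\[
P=\Delta+k^2,\qquad \gamma=\{\rho=1,\ y=0\},\qquad T_\varepsilon=\{|\rho-1|<\varepsilon,\ |y|<\varepsilon\}.
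\]

\begin{theoremA}
There is an absolute constant $C$ with the following property. Let $a\ge3$. For each real $k\ge3$, let $W_k$ be a real solution of $\Delta W_k+k^2W_k=0$ in $B(0,3)\subset\R^3$ with $|W_k|\le e^{k^a}$. Then there exist a domain $\Omega\subset B(0,2)$ with local Lipschitz constant $Ca$, whose boundary contains $\gamma$ and is $C^\infty$ outside $\gamma$, normalized Dirichlet eigenfunctions $u_j$ with eigenvalues $\lambda_j$, and numbers $k_j\to\infty$, $t_j>0$ such that
\begin{equation}\label{eq:univ}
|\lambda_j-k_j^2|+\|u_j\|_{L^2(\R^3\setminus T_\varepsilon)}+\|t_ju_j-W_{k_j}\|_{L^2(K)}<e^{-k_j^a}
\end{equation}
for every $\varepsilon>0$, every compact $K\subset\Omega$, and all $j\ge j(\varepsilon,K)$.
\end{theoremA}

From now on $a$ and the functions $W_k$ are fixed. We also fix a smooth convex domain $\Omega_0\subset B(0,2)$ that coincides with $\{\rho<1\}$ in $T_{1/2}$. Two small absolute constants $\varepsilon_0$ and $\delta$ will be chosen below. We set
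\[
\alpha=2a,\qquad \xi=\delta^4/\alpha,\qquad
\e=-\partial_\rho-\varepsilon_0\partial_\vartheta+\tfrac\xi2\,\partial_y .
\]

\begin{definition}
A domain with connected $C^\infty$ boundary is admissible if it coincides with $\Omega_0$ outside a compact subset of $T_{1/4}\cap\{y>0\}$ and $\nu\cdot\e<-\xi/10$ at all its boundary points in $T_{1/4}$.
\end{definition}

The domain $\Omega_0$ is admissible. Theorem $1'$ will follow by iterating the next statement.

\begin{theorem}\label{th:step}
Let $\Omega'$ be admissible, let $K\subset\Omega'$ be compact, and let $\varepsilon>0$. There exist an admissible domain $\Omega''\supset K$ that coincides with $\Omega'$ outside $T_\varepsilon$, a simple Dirichlet eigenvalue $\lambda$ of $\Omega''$ with a normalized eigenfunction $u$, and numbers $k>1/\varepsilon$, $t>0$ such that
\begin{equation}\label{eq:step}
|\lambda-k^2|+\|u\|_{L^2(\R^3\setminus T_\varepsilon)}+\|tu-W_k\|_{L^2(K)}<e^{-k^a}.
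\end{equation}
\end{theorem}

\subsection{Some facts about the Helmholtz equation}
The first lemma is standard. It follows by applying the interpolation inequalities of \cite{LR} (see also \cite[Section 5]{LL}) to the function $v(X)\sinh kt$.

\begin{lemma}[Lebeau, Robbiano]\label{l:LR}
Let $U$ be a bounded domain, let $B\Subset U$ be a ball, and let $E\subset U$ be compact. There are $C>0$ and $\theta\in(0,1)$ such that for all $k\ge1$ and $v\in H^2(U)$,
\begin{equation}\label{eq:LR2}
\|v\|_{L^2(E)}\le e^{Ck}\big(\|Pv\|_{L^2(U)}+\|v\|_{L^2(B)}\big)^\theta\|v\|_{H^1(U)}^{1-\theta}.
\end{equation}
If $\partial U$ is smooth and $v=0$ on $\partial U$, then
\begin{equation}\label{eq:LR1}
\|v\|_{H^1(U)}\le e^{Ck}\big(\|Pv\|_{L^2(U)}+\|v\|_{L^2(B)}\big).
\end{equation}
\end{lemma}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{l:runge}
Let $U$ be a bounded smooth domain, let $K\subset U$ be a compact set with $U\setminus K$ connected, and let $B\Subset U\setminus K$ be a ball. There is $C$ such that the following holds for $k\ge1$ and $0<\varepsilon<1$. If $PW=0$ in $U$ and $\|W\|_{L^2(U)}\le1$, then there is $W'\in H^2(U)\cap H^1_0(U)$ such that $PW'=0$ outside $\overline B$,
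\[
\|W'-W\|_{L^2(K)}\le\varepsilon,\qquad \|W'\|_{L^2(U)}\le e^{Ck}\varepsilon^{-C}.
\]
\end{lemma}

\begin{lemma}\label{l:simple}
Let $u$ be a normalized Dirichlet eigenfunction, with eigenvalue $\lambda$, of a bounded $C^2$ domain $U$. Let $B$ be a ball centered on $\partial U$ in which $\partial U$ is smooth. For every $\varepsilon>0$ there is a vector field $\mathbf w\in C_0^\infty(B)$ with $\|\mathbf w\|_{C^1}<\varepsilon$ such that $(\mathrm{id}+\mathbf w)(U)$ has a simple eigenvalue $\lambda'$ whose normalized eigenfunction $u'$ satisfies $|\lambda'-\lambda|+\|u'-u\|_{L^2(\R^3)}<\varepsilon$.
\end{lemma}

\section{The fin and the weight}\label{s:fin}
In Sections \ref{s:fin}--\ref{s:step} we keep the assumptions of Theorem \ref{th:step}. Decreasing $\varepsilon$, we may assume that $\varepsilon<1/4$ and that $\Omega'$ coincides with $\Omega_0$ in $T_\varepsilon$. In these three sections we measure $y$ from the plane at height $\varepsilon/2$.

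The parameters are chosen in the following order: the absolute constant $\varepsilon_0$, a small absolute constant $\delta$, a number $d>0$ that is small in terms of $\delta$, $\xi$, and $\varepsilon$, and finally an integer $m\to\infty$. \emph{The constants in $O(\cdot)$ are absolute and do not depend on $\delta$. The constants $C,c$ may depend on everything except $m$.}

\subsection{The construction of the fin}
Fix a number $w_0>0$ and a function $\Theta\in C_0^\infty(-\frac1{10},\frac1{10})$ such that
\[
0\le\Theta\le1,\qquad \Theta'\le\tfrac1{10},\qquad \Theta'=-4\ \text{ on }[-3w_0,3w_0],
\]
and put $\varepsilon_0=w_0/100$. Let
\[
R=1+d,\qquad x=R-\rho,\qquad \tau=\vartheta+\varepsilon_0x\in\R/2\pi\mathbb Z .
\]
Then $\e x=1$ and $\e\tau=0$. Let $\ell_j=2\pi2^{-j}$. Denote by $j_0$ and $J$ the least integers with $\ell_{j_0}\le\xi d/10$ and $\ell_J\le\xi m^{-1/2}$, and put
\[
x_1=\ell_{j_0}/\xi,\qquad x_0=\ell_J/\xi .
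\]
Thus $x_1$ does not depend on $m$, and $x_0$ is comparable to $m^{-1/2}$.

Fix $g\in C_0^\infty(0.7,2.3)$ with $0\le g\le1$ and $g=1$ on $[0.8,2.2]$. For $j<J$, let $\iota_j=1$ and $g_j(x)=g(\xi x/\ell_j)$. The grooves of generation $J$ will be narrower and will start abruptly. We put $\iota_J=\delta^2$ and let $g_J$ be the product of $g(\xi x/\ell_J)$ and a rescaled smooth step that increases from $0$ to $1$ on $[x_0,x_0+\delta\ell_J/10]$. Define
\[
G_0=\xi x+\frac{\delta}{\varepsilon_0}\sum_{j=j_0}^J\sum_{\tau_*}\iota_j\ell_j\,\Theta\Big(\frac{\tau-\tau_*}{\iota_j\ell_j}\Big)g_j(x),
\]
where $\tau_*$ runs over the odd multiples of $\ell_j$ in $\R/2\pi\mathbb Z$. The terms of the double sum have disjoint supports: equal or consecutive generations are separated in $\tau$, and the other pairs in $x$. To each term we associate a \emph{mirror}
\[
\{|\tau-\tau_*|\le2w_0\iota_j\ell_j,\ x\in I_j\},
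\]
where $I_j=[0.9\,\ell_j/\xi,\,2.1\,\ell_j/\xi]$ for $j<J$ and $I_J=[x_0+\delta\ell_J/5,\,2.1\,x_0]$.

We need the mirrors to be exactly flat. On a slightly larger rectangle around a mirror, $G_0$ is an affine function of $(\rho,\vartheta)$ with bounded slopes. Hence it differs there from its first order Taylor polynomial in $(X_1,X_2)$ by $O(x^2)$, and the gradients differ by $O(x)$. We replace $G_0$ by this polynomial on the mirror, using a cutoff function in the larger rectangle whose derivatives of order $i$ are at most $C_i(\delta,\xi)x^{-i}$. When $d$ is small, this changes the gradient by at most $\xi^2$. Denote the resulting function by $G$. It equals $\xi x$ for $x\le x_0$ and for $x\ge d/4$, and
\begin{equation}\label{eq:G}
G=\xi x(1+O(\delta)),\qquad \nabla G=O(\delta),\qquad \partial_xG\le\delta/5,\qquad \e G\ge3\xi/4 .
\end{equation}
Indeed, differentiating $\Theta$ contributes at most $\delta/10$ to $\partial_xG$ and nothing to $\e G$. Differentiating $g$ contributes $O(\delta\xi)$, and the step in $g_J$ contributes a nonnegative term $O(\delta^2)$. Moreover,
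\begin{equation}\label{eq:mirror}
\text{on each mirror $G$ is affine in $(X_1,X_2)$ and }\ \partial_xG=-4\delta+O(\xi).
\end{equation}

We add to $\Omega'$ the fin $\{0<x\le d,\ 0<y<G\}$ and round off its three circular edges, so that the normal turns monotonically in the $(x,y)$-plane. The two edges on the cylinder are rounded within $\{x>3d/4\}$, independently of $m$. The rim $x=0$ is rounded within $\{x<s_0\}$, where $s_0=m^{-2/3}$, by a fixed convex arc dilated by the factor $s_0$. We obtain a smooth domain $D\supset\Omega'$. By \eqref{eq:G}, we have $\nu\cdot\e\le-\xi/5$ on the \emph{floor} $y=0$, on the \emph{ceiling} $y=G$, and on the cylinder. The same then holds on the rounded edges, so $D$ is admissible.

Let $F$ be the part of the fin where $x<d/2$. Let $\Gamma$ be the set of boundary points of the fin with $x\le x_1$ and either $y=0$ or $x\le s_0$. Conditions on $x$ always refer to points of the fin. A cutoff function of $x$ that is constant for $x\ge d/4$ is extended to the rest of $D$ by that constant. We denote by $D_*$ the domain $D$ for one fixed large value of $m$. For all large $m$, the domains $D$ and $D_*$ coincide outside $\{x\le x_1/20\}$.

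It remains to choose the frequency. Let $\Sigma$ be the planar wedge $\{0<y<\xi x,\ x<d\}$ with the vertex rounded as above. We define $k^2$ to be the lowest Dirichlet eigenvalue in $\Sigma$ of the operator
\begin{equation}\label{eq:op}
-\partial_x^2-\partial_y^2+(m^2-\tfrac14)(R-x)^{-2}.
\end{equation}
A test function supported in a disc of radius $cs_0$ near $x=2s_0$ shows that $|k^2-m^2R^{-2}|\le Cm^{4/3}$. In particular, $k$ is comparable to $m$.

\subsection{Polynomial losses}\label{ss:poly}
All our gains will be of order $\exp(-k^c)$ or better, so powers of $k$ are harmless. For a positive function $A$ we write
\[
f\preceq A\quad\text{if}\quad |\nabla^if|\le k^{C_i}A\ \text{ pointwise for every } i\ge0 .
\]
We call $A$ a \emph{weight} if $A\preceq A$. Sums, products, and quotients of weights are weights, and a weight changes by a bounded factor on balls of radius $k^{-C}$.

After dilation by $k$, the boundary of $D$ is a graph in each unit ball centered on it, with derivatives bounded independently of $m$. We use these charts to define Sobolev norms on $\partial D$. The constants in the embedding, trace, extension, interpolation, and product inequalities on $D$ and $\partial D$, and in the regularity estimates for the Dirichlet Laplacian, are then at most $k^C$.

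If $A$ is a weight on $D$, then $APA^{-1}-\Delta$ is a first order operator with coefficients $\preceq1$. Therefore
\begin{equation}\label{eq:ell}
\|Av\|_{H^{i+2}}\le k^{C}\big(\|APv\|_{H^i}+\|Av\|\big)\quad\text{if } v=0\text{ on }\partial D,\quad i=0,2 .
\end{equation}
Here and below, norms are taken over $D$ unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm. Note also that a function on $\partial D$ that is $\preceq A$, with tangential derivatives in the definition, has an extension $\preceq A$ supported within distance $k^{-C}$ of its support.

\subsection{A Carleman estimate}
In $\overline F$ we put
\[
r=x+x_0,\qquad Y=\frac{y}{\xi r},\qquad \Lambda=m^{1/8}x_0^{-\alpha},\qquad p=\Lambda\alpha r^{\alpha-1},
\]
and define
\[
\varphi=-\Lambda r^\alpha\Big(1+\delta^5\Big(Y-\frac{Y^2}{8}\Big)\Big),\qquad
\psi=(1+c_0)\varphi,\qquad c_0=\delta^5/16 .
\]
Then $e^\varphi$ is a weight, $\varphi\le-m^{1/8}$, and $p\xi r=\delta^4\Lambda r^\alpha\ge\delta^4m^{1/8}$. Since $\alpha\xi=\delta^4$, for $0\le Y\le2$ we have
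\begin{equation}\label{eq:phi}
\begin{gathered}
\varphi_x=-p\,(1+O(\delta^5Y)),\qquad \varphi_y=-\delta p\,(1-Y/4),\\
\varphi_{yy}=\frac{\delta p}{4\xi r},\qquad |\varphi_{xx}|+|\varphi_{xy}|=O\Big(\frac{\delta^4p}{\xi r}\Big).
\end{gathered}
\end{equation}
The angular direction is an eigenvector of the Euclidean Hessian of $\varphi$, with the eigenvalue $-\varphi_x/\rho>0$. Thus, for a vector $\zeta$ with radial and vertical components $\zeta_x$ and $\zeta_y$,
\begin{equation}\label{eq:hess}
\nabla^2\varphi(\zeta,\zeta)\ge\frac{p}{\xi r}\Big(\frac\delta5\,\zeta_y^2-O(\delta^4)\,\zeta_x^2\Big).
\end{equation}
Also $|\Delta\varphi|\le Cp/r$ and $|\Delta^2\varphi|\le Cp/r^3$.

\begin{lemma}\label{l:carl}
If $v\in H^2(D)\cap H_0^1(D)$ is supported in $\{x\le x_1\}$, then
\[
\|e^\psi v\|\le\|e^\psi Pv\|+k^C\|e^\psi\partial_\nu v\|_{L^2(\Gamma)} .
\]
\end{lemma}

\begin{proof}
The function $\psi$ is obtained from $\varphi$ by changing $\Lambda$, so it satisfies \eqref{eq:phi} and \eqref{eq:hess} with $p$ changed accordingly. We may assume that $v$ is real. For $f=e^\psi v$ we have $e^\psi Pv=Sf+Tf$, where
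\[
S=\Delta+k^2+|\nabla\psi|^2,\qquad T=-2\nabla\psi\cdot\nabla-\Delta\psi .
\]
Integration by parts gives
\begin{multline*}
2\int Sf\,Tf=4\int\nabla^2\psi(\nabla f,\nabla f)
+\int\big(4\nabla^2\psi(\nabla\psi,\nabla\psi)-\Delta^2\psi\big)f^2\\
-2\int_{\partial D}\partial_\nu\psi\,(\partial_\nu f)^2 .
\end{multline*}
By \eqref{eq:phi} and \eqref{eq:hess}, $\nabla^2\psi(\nabla\psi,\nabla\psi)\ge\delta^3p^3/(30\xi r)$. The definition of $T$ gives $|f_x|\le|Tf|/p+2\delta|f_y|+C|f|/r$, and so \eqref{eq:hess} implies
\[
4\nabla^2\psi(\nabla f,\nabla f)\ge-\frac{C}{pr}|Tf|^2-\frac{Cp}{r^3}f^2 .
\]
Since $pr\to\infty$ uniformly as $m\to\infty$, we obtain
\[
\|Sf+Tf\|^2\ge\|Tf\|^2+2\int Sf\,Tf\ge\|f\|^2-2\int_{\partial D}\partial_\nu\psi\,(\partial_\nu f)^2 .
\]
On the ceiling, $\partial_\nu\psi$ has the sign of $\psi_y-\psi_x\partial_xG\le p(-\delta/2+\delta/4)<0$. On $\Gamma$ we use the bound $|\nabla\psi|\le k^C$.
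\end{proof}

\section{Two families of approximate solutions}\label{s:two}
\subsection{The whispering gallery mode}
The first approximate solution lives between the rim and the first grooves.

\begin{lemma}\label{l:wg}
There exist a function $U_0\in C^\infty(\overline D)$, vanishing on $\partial D$ and supported in $\{x\le x_0\}$, and a weight $A\ge e^\varphi$ on the $1/k$-neighborhood of $\Gamma$ in $\overline D$, such that
\begin{enumerate}
\item[(i)] $PU_0\preceq e^{2\varphi}$ in $F$, and $U_0\preceq A$ where $A$ is defined;
\item[(ii)] $A=e^\varphi+|\partial_\nu U_0|$ on $\Gamma$, and $|\partial_\nu U_0|\ge1$ on $\Gamma\cap\{x\le x_0-\delta\ell_J\}$;
\item[(iii)] $e^{-im\vartheta}U_0$ is a real function of $(x,y)$, and the $L^2$ norm of $U_0$ over $\{x<x_0/2\}$ is at least $\exp(cm^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V>0$ be the ground state of \eqref{eq:op} in $\Sigma$, with $\max V=1$. Put $S(x)=\frac23(2R^{-3})^{1/2}mx^{3/2}$. Then $S(x_0)$ is comparable to $m^{1/4}$, and
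\[
V_{xx}+V_{yy}=q(x)V,\qquad |q-S'^2|\le C(m^2x^2+m^{4/3}).
\]
We claim that, uniformly for $x\le x_0$,
\begin{equation}\label{eq:agmon}
\log V\le-S(x)+o(m^{1/4})\ \text{ in }\Sigma,\qquad
\log|\partial_\nu V|\ge-S(x)-o(m^{1/4})\ \text{ on }\Gamma .
\end{equation}

Fix a small $\sigma>0$. On $[\sigma x_0,2x_0]$ we have $q=(1+o(1))S'^2>0$, so the function $E_1(x)=\exp\big(-(1-\sigma)(S(x)-S(\sigma x_0))\big)$ satisfies $E_1''\le qE_1$. By the maximum principle, $V\le E_1(x)+E_1(2x_0)\le2E_1(x)$ in this range. For $x\le\sigma x_0$ we use $V\le1$. As $\sigma$ is arbitrary, the first inequality in \eqref{eq:agmon} follows.

At the maximum point of $V$ we have $q\le0$, hence $x\le Cs_0$. After dilation by $1/s_0$, each set $\Sigma\cap\{x<Cs_0\}$ becomes a fixed domain, and the potential becomes bounded there. The Harnack inequality and the Hopf lemma give $V\ge c\dist(\cdot,\partial\Sigma)/s_0$ for $x\le2s_0/\xi$, which proves the second inequality for these $x$.

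Next, consider the rectangle $[2s_0/\xi,2x_0]\times[0,s_0]\subset\overline\Sigma$. Since $m^2x_0\gg m^{4/3}$, the function $E_2(x)=\exp(-(1+\sigma)S(x+\sigma x_0))$ satisfies $E_2''\ge(q_++\pi^2s_0^{-2})E_2$ there. The maximum principle for $\Delta-q_+$ gives
\[
V\ge c\,\sin(\pi y/s_0)\,\big(E_2(x)-E_2(2x_0)\big)
\]
in the rectangle. This completes the proof of \eqref{eq:agmon}.

Let $V_1(X)$ be the value of $|\partial_\nu V|$ at the point of $\partial\Sigma$ nearest to $X$. Since $V>0$ and $|q|\le Ck^2$, the boundary Harnack inequality, the Hopf lemma, and the Schauder estimates at scale $1/k$ show that $V\preceq V_1$ in the $1/k$-neighborhood of $\Gamma\cap\{x\le2x_0\}$. In particular, $V_1$ is a weight there.

Choose a cutoff $\chi_0(x)\preceq1$ with values in $[0,1]$, equal to $1$ for $x\le x_0-\delta\ell_J/2$ and to $0$ for $x\ge x_0-\delta\ell_J/4$. Put $S_*=S(x_0-3\delta\ell_J/4)$ and
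\[
U_0=\chi_0e^{S_*}\rho^{-1/2}Ve^{im\vartheta},\qquad A=e^\varphi+\chi_0e^{S_*}\rho^{-1/2}V_1 .
\]
The function $\rho^{-1/2}Ve^{im\vartheta}$ is annihilated by $P$, and the fin has no grooves for $x\le x_0$. Recall that $\delta\ell_J$ is a fixed multiple of $x_0$ and that $|\varphi|\le Cm^{1/8}$ for $x\le x_0$. By \eqref{eq:agmon} and the Schauder estimates, on the support of $\chi_0'$ both $e^{S_*}V$ and $e^{S_*}V_1$ are $\preceq\exp(-cm^{1/4})\le e^{2\varphi}$. Hence $A$ is a weight and (i) holds. Statement (ii) follows from the second inequality in \eqref{eq:agmon}. Finally, $V\ge1/2$ on a disc of radius $cs_0$ around its maximum point, which gives (iii).
\end{proof}

\subsection{Reflected beams}
The next lemma is the main step of the construction. A solution that vanishes on the floor consists of two beams. We arrange that one of them is negligible when it reaches the ceiling, and that the other one hits a mirror and is negligible when it returns to the floor.

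\begin{lemma}\label{l:beam}
Let $X_0$ be a point of the floor with $x_0-\delta\ell_J\le x(X_0)\le x_1$. There is a complex function $U\in C^\infty(\overline D)$, vanishing on $\partial D$ and supported in $\{x_0/2\le x\le2x_1\}$, such that, uniformly in $X_0$,
\[
PU\preceq e^{(1+2c_0)\varphi},\qquad
U\preceq e^\varphi\ \text{ for }y\le k^{-C},\qquad
|\partial_\nu U(X_0)|\ge e^{\varphi(X_0)} .
\]
\end{lemma}

\begin{proof}
\emph{The local picture.} Put $h=\xi x(X_0)$ and $\mu=hp(X_0)$, so that $cm^{1/8}\le\mu\le k^C$. We use Cartesian coordinates $(s,t,z)$ with the origin at $X_0$ and the unit of length $h$. The axes point in the directions of increasing $x$, $\vartheta$, and $y$ at $X_0$. Write $X'=(s,t)$ and let $\mathcal C$ be the part of $\overline F$ where $|X'|\le25$. By \eqref{eq:G}, the ceiling of $\mathcal C$ has height $1+O(\delta)$ and slope $O(\delta)$. In $\mathcal C$ we have
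\[
x=x(X_0)+h(s+O(d)),\qquad \tau=\tau(X_0)+h(t+\varepsilon_0s+O(d)).
\]
Moreover, \eqref{eq:phi}, \eqref{eq:hess}, and Taylor's formula give
\begin{equation}\label{eq:taylor}
\varphi-\varphi(X_0)\ge-\mu s-\mu\delta z-O(\mu\delta^4)|X'|^2\ge-\mu s-1.1\,\mu\delta .
\end{equation}
Since $\xi r(X_0)\le3h$, we also have $|\varphi|\le4\delta^{-4}\mu$ in $\mathcal C$. By the choice of $c_0$, it follows that
\begin{equation}\label{eq:negl}
\mathcal E:=e^{-\mu s-1.6\mu\delta}\le e^{-\varphi(X_0)}e^{(1+2c_0)\varphi}\quad\text{in }\mathcal C .
\end{equation}

Take $j=J$ if $x(X_0)\le2x_0$. Otherwise take the index $j<J$ for which $\ell_j\le h<2\ell_j$. In both cases $0.99\,\ell_j\le h\le2\ell_j$. Consecutive mirrors of generation $j$ are $2\ell_j$ apart in $\tau$. Hence the central line $\tau=\tau_*$ of one of them contains a point $Q'=(2\delta,t_*)$ with $|t_*|\le1.1$. Let $Q=(Q',z_*)$ be the point of the ceiling above it, and put
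\[
\theta=(\theta_1,\theta_2)=Q'/z_*,\qquad \theta_1=2\delta+O(\delta^2),\qquad|\theta|\le1.2 .
\]
Let $q(s,t)=b_1s^2+b_2t^2$, where
\[
b_1=\frac1{20},\ \ b_2=\frac{200}{w_0^2}\quad\text{if }j<J,\qquad
b_1=b_2=\frac{200}{w_0^2\delta^4}\quad\text{if }j=J .
\]
The ellipse $\{q(X'-Q')\le20\}$ is contained in the mirror. Indeed, on this ellipse
\[
|t-t_*|+\varepsilon_0|s-2\delta|\le0.6\,w_0\iota_j ,
\]
so $|\tau-\tau_*|\le2w_0\iota_j\ell_j$. The condition $x\in I_j$ is clear for $j<J$. For $j=J$ it holds because $x(Q)\ge x_0+0.9\,\delta\ell_J$ and the radius of the ellipse is less than $\delta^2$. By \eqref{eq:mirror}, over the ellipse the ceiling coincides with a plane $\Pi$. The slope of $\Pi$ is $O(\delta)$, and its slope in the direction $s$ is $-4\delta+O(\delta^2)$.

\emph{The two beams.} Define
\[
k_0=\Big(\frac{k^2h^2+\mu^2}{1+|\theta|^2}\Big)^{1/2},\qquad \beta=\frac{\mu}{k_0},\qquad
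\zeta_0=k_0\theta+(i\mu,0),\qquad \sigma_l=b_l\delta\mu .
\]
We always have $\beta^2\le2.44$. If $j=J$, then $\mu\le Cm^{1/8}$ and $kh\ge cm^{1/2}$, so $\beta\to0$ as $m\to\infty$. In both cases, therefore,
\begin{equation}\label{eq:b}
b_1\beta^2\le1/5,\qquad b_2^2\beta=O(1),\qquad 1\le b_2/b_1=O(1).
\end{equation}
Let $\kappa(\zeta)=(k^2h^2-\zeta\cdot\zeta)^{1/2}$ for $\zeta\in\mathbb C^2$. Since $\kappa(\zeta_0)^2=k_0^2(1-2i\beta\theta_1)$, the principal branch is holomorphic in a ball around $\zeta_0$ whose radius is an absolute multiple of $k_0$. In this ball $\operatorname{Re}\kappa\ge k_0/2$ and $\nabla^2\kappa=O(1/k_0)$. Also
\[
\kappa(\zeta_0)=k_0-2i\mu\delta+O(\mu\delta^2),\qquad
\nabla\kappa(\zeta_0)=-\theta-(i\beta,0)+O(\beta\delta).
\]
In the polydisc $|\omega_l|\le200\sigma_l$, $l=1,2$, we have $|\omega|=O(b_2\delta\mu)=O(\delta k_0)$, and \eqref{eq:b} gives
\begin{equation}\label{eq:kappa}
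\kappa(\zeta_0+\omega)=k_0-2i\mu\delta-\omega\cdot(\theta+(i\beta,0))+O(\mu\delta^2)
\end{equation}
with a holomorphic remainder. Integrating over the real points of this polydisc, we set
\[
U_\pm=\frac1{\sqrt{\sigma_1\sigma_2}}\int\exp\Big(i(\zeta_0+\omega)\cdot X'\pm i\kappa(\zeta_0+\omega)z-\frac{\omega_1^2}{4\sigma_1}-\frac{\omega_2^2}{4\sigma_2}\Big)\,d\omega .
\]
These functions are annihilated by $P$ in the whole space, and $U_+=U_-$ on the floor. We claim that, for $|X'|\le26$ and $|z|\le3$,
\begin{equation}\label{eq:beam}
U_\pm\preceq\exp\Big(-\mu s+\mu\delta\Big(\pm2z+\frac{z^2}5-q(X'\mp z\theta)+O(\delta|z|)\Big)\Big).
\end{equation}
To see this, insert \eqref{eq:kappa} and put $v=X'\mp z(\theta+(i\beta,0))$, so that $|v_l|\le50$. We have
\[
i\omega_lv_l-\frac{\omega_l^2}{4\sigma_l}=-\sigma_lv_l^2-\frac{(\omega_l-2i\sigma_lv_l)^2}{4\sigma_l}.
\]
Replace the interval of integration in $\omega_l$ by the two segments joining its endpoints to $2i\sigma_lv_l$. They stay in the disc $|\omega_l|\le200\sigma_l$, and $\operatorname{Re}(\omega_l-2i\sigma_lv_l)^2\ge0$ on them. Since
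\[
\operatorname{Re}(\sigma_1v_1^2+\sigma_2v_2^2)=\mu\delta\big(q(X'\mp z\theta)-b_1\beta^2z^2\big),
\]
we obtain the bound for $U_\pm$. Differentiation under the integral sign only adds powers of $k$, and \eqref{eq:beam} follows.

\emph{The reflection.} Let $\mathcal R$ be the reflection in $\Pi$, and let
\[
U_*=U_+-U_--U_+\circ\mathcal R .
\]
Then $PU_*=0$. We check that $U_*\preceq\mathcal E$ on the floor, on the ceiling, and in the lateral part $24\le|X'|\le25$ of $\mathcal C$.

If $X$ lies on the floor, then $\mathcal RX$ has height $2+O(\delta)$ and first coordinate $s+8\delta+O(\delta^2)$. By \eqref{eq:beam},
\begin{equation}\label{eq:back}
U_+\circ\mathcal R\preceq\exp\big(-\mu s+\mu\delta(-8+4+\tfrac45+O(\delta))\big)\le\mathcal E .
\end{equation}
The same holds for $0\le z\le1/\mu$. On the floor $U_*=-U_+\circ\mathcal R$, as required.

On the ceiling, \eqref{eq:beam} gives $U_-\preceq\exp(-\mu s+\mu\delta(-\frac95+O(\delta)))\le\mathcal E$. Over the ellipse, $U_+-U_+\circ\mathcal R$ vanishes on the ceiling. Let $X$ be a point of the ceiling with $q(X'-Q')\ge20$. Both $|z-z_*|$ and $|\mathcal RX-X|$ are $O(\delta)|X'-Q'|$. Since $Q'=z_*\theta$ and $b_2/b_1=O(1)$, the quantity $q(X'-z\theta)$ is at least $10$ at $X$ and at $\mathcal RX$. The first coordinates of these two points differ by $O(\delta^2)$. So $U_+$ and $U_+\circ\mathcal R$ are both $\preceq e^{-\mu s-7\mu\delta}$ at $X$.

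In the lateral part, the term $q(X'\mp z\theta)$ is at least $21^2/20>22$ at $X$ and at $\mathcal RX$. At both points $2|z|+z^2/5\le5$, and their first coordinates differ by at most $9\delta$. So all three terms of $U_*$ are $\preceq e^{-\mu s-7\mu\delta}$ there.

\emph{Conclusion.} Multiply $e^{\varphi(X_0)}U_*$ by a cutoff function of $X'$ that equals $1$ for $|X'|\le24$ and is supported in $|X'|<25$. By \eqref{eq:negl}, the boundary values of the product and its image under $P$ are $\preceq e^{(1+2c_0)\varphi}$. We define $U$ by subtracting an extension of these boundary values, as in Section \ref{ss:poly}. This gives the first estimate of the lemma.

For $0\le z\le1/\mu$, \eqref{eq:beam} gives $U_\pm\preceq\exp(-\mu s-\mu\delta|X'|^2/40)$. Together with \eqref{eq:back} and the first inequality in \eqref{eq:taylor}, this proves the second estimate.

Finally, $\operatorname{Re}\kappa\ge k_0/2$ and $\sigma_l\to\infty$ imply that $|\partial_z(U_+-U_-)(0)|\ge k_0\ge\mu/2$. The reflected beam and the extension are negligible at $X_0$, and the third estimate follows.
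\end{proof}

\subsection{A superposition}
\begin{lemma}\label{l:u0}
There is a real function $u_0\in C^\infty(\overline D)$, vanishing on $\partial D$ and supported in $\{x\le2x_1\}$, such that $\|u_0\|\ge\exp(cm^{1/4})$,
\[
Pu_0\preceq e^{(1+2c_0)\varphi},\qquad
u_0\preceq A\ \text{ in the $k^{-C}$-neighborhood $\mathcal N$ of }\Gamma,
\]
and
\begin{equation}\label{eq:moment}
\int_\Gamma\big(A/|\partial_\nu u_0|\big)^{1/2}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:beam} at the points of a $k^{-M}$-net in the part of the floor that it covers. If the constant $M$ is large, then every point of this part satisfies $|\partial_\nu U|\ge e^\varphi/2$ for one of the resulting beams.

Let $f_1,\dots,f_I$ be the real and imaginary parts of these beams and of $U_0$; here $I\le k^C$. By Lemma \ref{l:wg}(ii), for each $X\in\Gamma$ there is $i$ with $|\partial_\nu f_i(X)|\ge A(X)/8$. Put $u_0=\sum_ic_if_i$, where the coefficients $c_i$ are independent and uniformly distributed in $[1,2]$. Integrating first in the coefficient chosen for $X$, we see that the expectation of $(A/|\partial_\nu u_0|)^{1/2}$ at $X$ is bounded by an absolute constant. Hence \eqref{eq:moment} holds for some choice of the coefficients.

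The other properties hold for every choice. For the bound on $\|u_0\|$ we use that the beams vanish for $x<x_0/2$.
\end{proof}

\section{Proof of Theorem \ref{th:step}}\label{s:step}
Let $N=\Lambda(x_1/3)^\alpha$. This number is comparable to $k^{a+1/8}$. Put $F_0=\{x<x_1/6\}$. Since $\alpha\ge6$, for large $m$ we have
\begin{equation}\label{eq:N}
\psi\ge-N/2\ \text{ in }F_0,\qquad \psi\le-2N\ \text{ in }F\cap\{x\ge x_1/2\}.
\end{equation}
Fix a cutoff $\chi_1(x)$ with values in $[0,1]$, equal to $1$ for $x\le x_1/2$ and to $0$ for $x\ge0.9\,x_1$. By \eqref{eq:N}, the functions
\[
A_1=\chi_1e^\psi+e^{-N},\qquad A_2=\chi_1e^\psi+e^{-N+k^a}
\]
are weights on $D$, and $e^\psi\le A_1$ in $F$.

Let $\widetilde\nu\preceq1$ be a vector field supported in $\mathcal N$ and equal to $\nu$ on $\Gamma$. We will move the boundary along the field
\[
\mathbf v=\chi_1e^\psi A^{-1}\widetilde\nu .
\]
Put $b=\mathbf v\cdot\nabla u_0$. Then
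\begin{equation}\label{eq:v}
\mathbf v\preceq e^\psi/A\le e^{c_0\varphi},\qquad b\preceq A_1,\qquad
b=\chi_1e^\psi\,\partial_\nu u_0/A\ \text{ on }\Gamma .
\end{equation}

\subsection{The linearized problem}
\begin{lemma}\label{l:lin}
There is a linear map that assigns to each real $\Phi\in H^2(D)$ a pair of real functions $f,w\in H^4(D)$ such that
\[
Pw=\Phi\ \text{ in }D,\qquad w+bf=0\ \text{ on }\partial D,
\]
and $\|f\|_{H^4}+\|w/A_2\|_{H^4}\le k^C\|\Phi/A_1\|_{H^2}$.
\end{lemma}

\begin{proof}
Let $v\in H^2(D)\cap H^1_0(D)$. Lemma \ref{l:carl}, applied to $\chi_1v$, and \eqref{eq:N} give
\[
\|\chi_1e^\psi v\|\le\|\chi_1e^\psi Pv\|+Ce^{-2N}\|v\|_{H^1}+k^C\|\chi_1e^\psi\partial_\nu v\|_{L^2(\Gamma)} .
\]
Fix a ball $B_*\Subset F\cap\{x_1/10<x<x_1/8\}$. Multiply $v$ by a cutoff that equals $0$ for $x\le x_1/15$ and $1$ for $x\ge x_1/12$, and apply \eqref{eq:LR1} in the fixed domain $D_*$ with the ball $B_*$. Together with the Caccioppoli inequality, this gives $\|v\|_{H^1}\le e^{Ck}(\|Pv\|+\|v\|_{L^2(F_0)})$. Thus, by \eqref{eq:N},
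\[
e^{-N}\|v\|_{H^1}\le e^{-N+Ck}\|Pv\|+e^{-N/2+Ck}\|\chi_1e^\psi v\| .
\]
We add the two displayed inequalities, absorb the small terms, and use \eqref{eq:ell}. The result is
\begin{equation}\label{eq:dual1}
\Xi:=\|A_1v\|_{H^2}\le k^C\big(\|A_2Pv\|+\|\chi_1e^\psi\partial_\nu v\|_{L^2(\Gamma)}\big).
\end{equation}

Next we weaken the boundary term. The norm of $A_1\partial_\nu v$ in $H^{1/2}(\partial D)$, and hence in $L^4(\partial D)$, is at most $k^C\Xi$. By \eqref{eq:moment}, the part of $\Gamma$ where $|\partial_\nu u_0|<k^{-M}A$ has area at most $Ck^{-M/2}$. H\"older's inequality on this part and \eqref{eq:v} on the rest of $\Gamma$ give
\[
\|\chi_1e^\psi\partial_\nu v\|_{L^2(\Gamma)}\le k^{C-M/8}\,\Xi+k^M\|b\,\partial_\nu v\|_{L^2(\partial D)},
\]
with $C$ independent of $M$. We fix $M$ so large that the first term is absorbed in \eqref{eq:dual1}. Since $b\preceq A_1$, interpolation between $H^{1/2}$ and $H^{-7/2}$ gives
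\[
\|b\,\partial_\nu v\|_{L^2(\partial D)}\le k^C\,\Xi^{7/8}\,\|b\,\partial_\nu v\|_{H^{-7/2}(\partial D)}^{1/8}.
\]
Young's inequality now yields
\begin{equation}\label{eq:dual2}
\|A_1v\|\le k^C\big(\|A_2Pv\|+\|b\,\partial_\nu v\|_{H^{-7/2}(\partial D)}\big).
\end{equation}

By \eqref{eq:dual2}, the map $(A_2Pv,\,b\,\partial_\nu v)\mapsto\int\Phi v$ is a well defined linear functional of norm at most $k^C\|\Phi/A_1\|$ on a subspace of $L^2(D)\times H^{-7/2}(\partial D)$. Extend it by continuity, and by zero on the orthogonal complement. We obtain $w\in L^2(D)$ and $f\in H^{7/2}(\partial D)$, depending linearly on $\Phi$, such that
\[
\int_D\Phi v=\int_Dw\,Pv+\int_{\partial D}bf\,\partial_\nu v\qquad\text{for all }v\in H^2(D)\cap H_0^1(D).
\]
After a linear extension of $f$ to $D$, we have $\|w/A_2\|+\|f\|_{H^4}\le k^C\|\Phi/A_1\|$. By Green's formula, the last identity means that
\[
\int_D(w+bf)Pv=\int_D(\Phi+P(bf))\,v .
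\]
The Dirichlet Laplacian is self-adjoint, so $w+bf\in H^2(D)\cap H^1_0(D)$ and $Pw=\Phi$. It remains to apply \eqref{eq:ell} to $w+bf$ with the weight $1/A_2$ and $i=2$.
\end{proof}

\subsection{Moving the boundary}
We may enlarge $K$ to the set of points of $\Omega'$ whose distance to $\partial\Omega'$ is at least some small positive number. Then $D_*\setminus K$ is connected. Apply Lemma \ref{l:runge} in $D_*$ to a normalized multiple of $W_k$, with the ball $B_*$ and the accuracy $e^{-3k^a}$. Multiply the result by a cutoff that equals $0$ for $x\le2x_1/15$ and $1$ for $x\ge x_1/7$. By elliptic regularity, we get $\widetilde W\in C^\infty(\overline D)$ such that $\widetilde W=0$ on $\partial D$, the function $P\widetilde W$ vanishes outside $F_0$, and
\begin{equation}\label{eq:W}
\widetilde W\preceq e^{Ck^a},\qquad \|\widetilde W-W_k\|_{L^2(K)}\le Ce^{-2k^a}.
\end{equation}
Put $u_1=e^{-N+3k^a}\widetilde W$.

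For a vector field $\eta$ that is small in $C^2$, let $P_\eta$ be the pull-back of $P$ by $\mathrm{id}+\eta$, so that
\begin{equation}\label{eq:pull}
P_\eta\big(v\circ(\mathrm{id}+\eta)\big)=(Pv)\circ(\mathrm{id}+\eta).
\end{equation}
The coefficients of the second order operator $P_\eta-P$ are universal smooth functions of $\nabla\eta$ and $\nabla^2\eta$ that vanish at the origin. Comparing the terms of first order in $\eta$ in \eqref{eq:pull}, we see that
\[
P_\eta(u_0+\eta\cdot\nabla u_0)=Pu_0+\eta\cdot\nabla Pu_0+\mathcal Q(\eta).
\]
Here $\mathcal Q(\eta)$ is a linear combination of the derivatives of $u_0$ of order at most three. Its coefficients are universal smooth functions of $(\eta,\nabla\eta,\nabla^2\eta)$ that vanish to second order at the origin.

We take $\eta=f\mathbf v$ and look for a solution of $P_\eta\widetilde u=0$ in the form
\[
\widetilde u=u_0+\eta\cdot\nabla u_0+u_1+w=u_0+u_1+bf+w .
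\]
The Dirichlet condition becomes $w+bf=0$ on $\partial D$. The equation becomes $Pw=\Phi(f,w)$, where
\[
-\Phi(f,w)=Pu_0+\eta\cdot\nabla Pu_0+\mathcal Q(\eta)+Pu_1+(P_\eta-P)(u_1+w).
\]

Consider the ball $\|f\|_{H^4}+\|w/A_2\|_{H^4}\le1$. The space $H^2(D)$ is an algebra and is stable under composition with smooth functions. So for each of the five terms, the $H^2$ norm of its quotient by $A_1$, and the Lipschitz constant of this quotient with respect to $(f,w)$, are at most $k^C$ times the supremum of the corresponding ratio of weights. We bound these ratios.

For the first two terms, the ratio is $e^{(1+2c_0)\varphi}/A_1\le e^{c_0\varphi}$. For the third, it is $A(e^\psi/A)^2/A_1\le e^{c_0\varphi}$. The fourth term vanishes outside $F_0$, so its ratio is at most $e^{-N/2+Ck^a}$. The last term vanishes outside $F$, and its ratio is
\[
e^{c_0\varphi}\big(A_2+e^{-N+Ck^a}\big)/A_1 .
\]
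This is at most $3e^{c_0\varphi}$ where $\psi\ge-N/2$, and at most $e^{-c_0N/4+Ck^a}$ elsewhere.

Since $\varphi\le-m^{1/8}$ and $N\ge ck^{a+1/8}$, all the ratios are at most $\exp(-ck^{1/8})$. Therefore, for large $m$, the composition of $\Phi$ with the map of Lemma \ref{l:lin} is a contraction of the ball into itself. Let $(f,w)$ be its fixed point.

We have $\|\eta\|_{H^4}\le\exp(-ck^{1/8})$. Hence $\mathrm{id}+\eta$ extends to a $C^2$ diffeomorphism of $\R^3$ that equals the identity outside a small neighborhood of $\Gamma$ and tends to the identity in $C^2$ as $m\to\infty$. The $C^2$ domain $D'=(\mathrm{id}+\eta)(D)$ still satisfies $\nu\cdot\e<-\xi/10$ in $T_{1/4}$. The function $u'=\widetilde u\circ(\mathrm{id}+\eta)^{-1}$ solves $Pu'=0$ in $D'$ and vanishes on $\partial D'$. Its norm is at least $1$, because $\|u_0\|\ge\exp(cm^{1/4})$ and $|u_1+bf+w|\le k^C$. Thus $k^2$ is a Dirichlet eigenvalue of $D'$.

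In $D\setminus F$ we have $u'=u_1+w$ and $|w|\le k^Ce^{-N+k^a}$. By \eqref{eq:W},
\[
\|u'\|_{L^2(\R^3\setminus T_\varepsilon)}\le e^{-N/2},\qquad
\|e^{N-3k^a}u'-W_k\|_{L^2(K)}\le k^Ce^{-2k^a}.
\]
So \eqref{eq:step} holds for $D'$, $\lambda=k^2$, and the normalization of $u'$, once $m$ is large. We fix such $m$.

Now apply Lemma \ref{l:simple} in a small ball centered on the floor at $x=d/3$, to make the eigenvalue simple. After that, replace $\eta$ by a smooth field that is close to it in $C^1$. The eigenvalue remains simple, and the strict inequalities \eqref{eq:step} and $\nu\cdot\e<-\xi/10$ survive both operations. The resulting domain is $\Omega''$. \qed

\section{Eigenfunctions of the limit domain}\label{s:eigen}
\subsection{Proof of Theorem $1'$}
Starting with $\Omega_0$, we construct admissible domains $\Omega_j$ and numbers $\varepsilon_j\downarrow0$ by induction. We apply Theorem \ref{th:step} to $\Omega_{j-1}$, $\varepsilon_j$, and
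\[
K_j=\{X:\dist(X,\R^3\setminus\Omega_{j-1})\ge1/j\}.
\]
This gives $\Omega_j$, $k_j$, $t_j$, and a simple eigenvalue of $\Omega_j$.

Consider open sets that coincide with $\Omega_j$ outside $T_\varepsilon$, and let $\varepsilon\to0$. Every function in $C_0^\infty(\Omega_j)$ is eventually a test function for these sets. Every weak $H^1$ limit of functions from their $H^1_0$ spaces vanishes almost everywhere outside the smooth domain $\Omega_j$, and so belongs to $H^1_0(\Omega_j)$. By the min-max principle, the eigenvalues converge to those of $\Omega_j$. For a simple eigenvalue, the normalized eigenfunctions converge in $L^2(\R^3)$, up to sign. We can therefore choose $\varepsilon_{j+1}<\varepsilon_j/2$ so small that \emph{every} open set coinciding with $\Omega_j$ outside $T_{\varepsilon_{j+1}}$ has an eigenfunction satisfying \eqref{eq:step} with $k_j,t_j,\varepsilon_j,K_j$. We also require that $\Omega_j$ coincide with $\Omega_0$ in $T_{2\varepsilon_{j+1}}$.

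Let $\Omega$ be the subset of $\R^3\setminus\gamma$ that coincides with $\Omega_j$ outside $T_{\varepsilon_{j+1}}$ for each $j$. It is the domain $\Omega_0$ with a sequence of disjoint fins attached, and its boundary is smooth outside $\gamma$.

Let $X_*\in\gamma$. In a small ball around $X_*$, independent of $j$, we have $\nu\cdot\e(X_*)<-\xi/20$ on $\partial\Omega_j$. Thus there is a cone around $\e(X_*)$, with aperture an absolute multiple of $\xi$, whose directions all point into $\Omega_j$ at every boundary point in this ball. Hence, in a fixed smaller ball, each $\Omega_j$ is the region above the graph of a function with Lipschitz constant $O(1/\xi)$. These functions converge uniformly, so the same is true for $\Omega$. Since $1/\xi=2\delta^{-4}a$, the local Lipschitz constant of $\Omega$ is at most an absolute multiple of $a$.

Finally, each compact subset of $\Omega$ lies in $K_j$ for large $j$, and \eqref{eq:univ} follows. \qed

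\subsection{Proofs of Theorem \ref{th:main} and Corollary \ref{c:heat}}
We apply Theorem $1'$ to
\[
W_k(X)=\cos(MX_1)\exp\big(\sqrt{M^2-k^2}\,X_2\big),\qquad M=k^{a-1}.
\]
Write $k=k_j$. The function $v=t_ju_j-W_k$ satisfies $\Delta v+\lambda_jv=(k^2-\lambda_j)W_k$ in $\Omega$, and $|W_k|\le e^{3M}$. By \eqref{eq:univ} and the interior elliptic estimates, $|v|\le\exp(-k^a/2)$ on any given compact subset of $\Omega$ for large $j$. Therefore
\[
t_ju_j=\exp\big(\sqrt{M^2-k^2}\,X_2\big)\big(\cos(MX_1)+o(1)\big)\quad\text{uniformly in }2B .
\]
It follows that $N(u_j,B)\ge c(B)M$. Moreover, every segment of length $l$ in $B$ parallel to the $X_1$-axis contains at least $Ml/\pi-2$ zeros of $u_j$. Integrating over such segments, we get $\h^2(Z(u_j)\cap B)\ge c(B)M$.

Since $a\ge3$, we have $M/\lambda_j^{a/4}\to\infty$. This proves the first two inequalities of Theorem \ref{th:main} for $n=3$, with the exponent $a/4$. The third one follows directly from \eqref{eq:univ}.

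For $n>3$ we take $\Omega\times(0,1)^{n-3}$ and multiply $u_j$ by the normalized ground state of the cube. Near a boundary point, the two factors are invariant under small translations from cones of aperture comparable to $1/a$ and to $1$ respectively. So the product has local Lipschitz constant at most $C_na$. It remains to choose $a=L/C_n$. \qed

\begin{proof}[Proof of Corollary \ref{c:heat}]
Null controllability in time $T$ from an open set $\omega$ is equivalent to the inequality
\[
\|e^{T\Delta}f\|_{L^2(\Omega)}^2\le C\int_0^T\|e^{t\Delta}f\|_{L^2(\omega)}^2\,dt,\qquad f\in L^2(\Omega).
\]
If $\dist(\omega,\gamma)>0$, then for $f=u_j$ this inequality and \eqref{eq:univ} give $e^{-2\lambda_jT}\le CTe^{-2k_j^a}$. This is false for large $j$, since $a\ge3$. The spectral inequality would imply $\|u_j\|_{L^2(\omega)}\ge e^{-C\sqrt{\lambda_j}}$, which is false as well.

For (ii), take the obstacle $\overline{T_{1/3}}\setminus\Omega$, which is a Lipschitz solid torus. Let $\chi\in C_0^\infty(T_{1/3})$ equal $1$ on $T_{1/4}$. The function $\chi u_j$ belongs to $H^1_0$ of the exterior domain and has bounded support, so it is outgoing. Its norm tends to $1$. By \eqref{eq:univ} and the Caccioppoli inequality, $\|(\Delta+\lambda_j)(\chi u_j)\|_{L^2}\le Ck_je^{-k_j^a}$. Hence the cut-off resolvent at the frequency $\sqrt{\lambda_j}$ has norm at least $ck_j^{-1}e^{k_j^a}$. Since $a$ is arbitrary, (ii) follows.
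\end{proof}

\subsection{Proof of Proposition \ref{p:upper}}
We may assume that $\lambda$ is large. Let $h(X,t)=u_\lambda(X)e^{\sqrt\lambda t}$. We use two facts about this harmonic function, both recalled in \cite[Section 3]{LMNN}. For balls $B'$ with $8\overline{B'}\subset\Omega\times\R$, we have the three ball inequality
\[
\sup_{\frac32B'}|h|\le C_n\big(\sup_{B'}|h|\big)^{1/2}\big(\sup_{4B'}|h|\big)^{1/2}
\]
and the Donnelly--Fefferman bound $\h^n(Z(h)\cap B')\le C(B')(N(h,4B')+1)$.

By the one-dimensional Poincar\'e inequality in the boundary charts, the integral of $u_\lambda^2$ over the $s$-neighborhood of $\partial\Omega$ is at most $Cs^2\lambda$. Hence there is a point $X$ with $|u_\lambda(X)|\ge c$ and $\dist(X,\partial\Omega)\ge c\lambda^{-1/2}$.

If $X$ is close to the boundary, we move from it vertically in a boundary chart. At height $s$ above the graph we place a ball of radius $s/(20L)$, and then increase the height by half of this radius. After at most $C_nL\log\lambda+C$ steps we are at a fixed distance from the boundary. A bounded number of further steps takes us to any fixed small interior ball $B_0$. Each ball of the chain is contained in the $\frac32$-dilate of the next one.

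We regard these balls as balls in $\R^{n+1}$ centered at $t=0$. Since $|u_\lambda|\le C\lambda^{n/4}$, we have $|h|\le \mathcal M=e^{C\sqrt\lambda}$ on their fourfold dilates. By the three ball inequality, the quantity $\log(C_n^2\mathcal M/\sup|h|)$ at most doubles at each step. Therefore
\[
\sup_{B_0}|u_\lambda|\ge\exp(-C\lambda^{C_nL}),
\]
with a new constant $C_n$. The mean value inequality for $h$ turns this into the same lower bound for the $L^2$ norm over $2B_0$. As $B_0$ is arbitrary, we obtain the bounds for the last two terms in the proposition, and for the doubling index of $h$ in each fixed small interior ball. Covering $\overline B\times[0,1]$ by finitely many such balls and using $Z(h)=Z(u_\lambda)\times\R$, we get the bound for the first term. \qed

\appendix
\section*{Appendix: Proofs of two auxiliary lemmas}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{A.\arabic{subsection}}

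\subsection{Quantitative Runge approximation}
We prove Lemma \ref{l:runge} by duality, as in \cite{RS}. Norms and scalar products are those of $L^2(U)$. Fix $\chi\in C_0^\infty(U)$ equal to $1$ near $K$. For $g\in L^2(K)$, extended by zero, and $v\in H^2(U)\cap H_0^1(U)$, put
\[
E=\|Pv-g\|+\|v\|_{L^2(B)} .
\]
We have
\[
\langle g,W\rangle=\langle g-Pv,\chi W\rangle+\langle v,P(\chi W)\rangle .
\]
The function $P(\chi W)$ has norm at most $Ck$ and is supported in a fixed compact subset of $U\setminus K$. By \eqref{eq:LR1}, $\|v\|_{H^1(U)}\le e^{Ck}(E+\|g\|)$. Applying \eqref{eq:LR2} in the domain $U\setminus K$, where $g=0$, we obtain
\[
|\langle g,W\rangle|\le e^{Ck}\big(E+E^\theta\|g\|^{1-\theta}\big)\le\varepsilon\|g\|+e^{Ck}\varepsilon^{-C}E .
\]
By the Hahn--Banach theorem, there are $f_1\in L^2(K)$, $W'\in L^2(U)$, and $f_2\in L^2(B)$ such that $\|f_1\|\le\varepsilon$, $\|W'\|\le e^{Ck}\varepsilon^{-C}$, and
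\[
\langle g,W\rangle=\langle g,f_1\rangle+\langle g-Pv,W'\rangle+\langle v,f_2\rangle\quad\text{for all $g$ and $v$}.
\]
Taking $v=0$ gives $W'=W-f_1$ on $K$. Taking $g=0$ and using self-adjointness gives $W'\in H^2(U)\cap H_0^1(U)$ and $PW'=f_2$. \qed

\subsection{Making an eigenvalue simple}
We prove Lemma \ref{l:simple}. Let $E$ be the real eigenspace of $\lambda$. We may assume that $\dim E\ge2$. Let $\mathcal S$ be the linear space of symmetric operators on $E$ given by the forms
\[
(v,v')\mapsto\int_{\partial U}(\mathbf w\cdot\nu)\,\partial_\nu v\,\partial_\nu v',\qquad \mathbf w\in C_0^\infty(B).
\]
Suppose that a unit vector $v$ is an eigenvector, with a simple eigenvalue, of the operator corresponding to $\mathbf w$. By Hadamard's formula and analytic perturbation theory \cite[Chapter VII]{K}, for small $t\ne0$ the domain $(\mathrm{id}+t\mathbf w)(U)$ has a simple eigenvalue that tends to $\lambda$ as $t\to0$, and its eigenfunction tends to $v$. So it is enough to find such vectors $v$ arbitrarily close to $u$.

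By Cauchy uniqueness, the normal derivative of a nonzero element of $E$ cannot vanish on an open subset of $\partial U\cap B$. Hence, for $v\ne0$, no nonzero $v'\in E$ is orthogonal to $\mathcal Sv$. In other words, the map $S\mapsto Sv$ sends $\mathcal S$ onto $E$. It follows that
\[
\mathcal V=\{(v,S):\ \|v\|=1,\ S\in\mathcal S,\ Sv\in\R v\}
\]
is a real analytic vector bundle over the unit sphere of $E$. In particular, it is a connected real analytic manifold.

The determinant of the restriction of $S-\langle Sv,v\rangle$ to $v^\perp$ is an analytic function on $\mathcal V$. It is nonzero exactly when the eigenvalue of $v$ is simple. The space $\mathcal S$ is closed, so it contains the forms $\partial_\nu v(X)\,\partial_\nu v'(X)$ for $X\in\partial U\cap B$, and some of these have rank one. Thus our analytic function does not vanish identically. It is therefore nonzero at points of $\mathcal V$ arbitrarily close to $(u,0)$. \qed

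\begin{thebibliography}{99}
\bibitem{A} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, \emph{Observability inequalities and measurable sets}, J. Eur. Math. Soc. 16 (2014), 2433--2475.
\bibitem{Ba} J. A. B\'arcena-Petisco, \emph{Null controllability of the heat equation in pseudo-cylinders by an internal control}, ESAIM Control Optim. Calc. Var. 26 (2020), Paper 122.
\bibitem{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998), 1--29.
\bibitem{CZ} Y. Cai, J. Zhuge, \emph{The sharp estimate of nodal sets for Dirichlet Laplace eigenfunctions in polytopes}, arXiv:2403.00279.
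\bibitem{CS} S. N. Chandler-Wilde, S. Sadeghi, \emph{The cut-off resolvent can grow arbitrarily fast in obstacle scattering}, arXiv:2508.16958.
\bibitem{DF} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.
\bibitem{DF1} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions: Riemannian manifolds with boundary}, in: Analysis, et cetera, Academic Press, 1990, 251--262.
\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, \emph{High-energy eigenfunctions of the Laplacian on the torus and the sphere with nodal sets of complicated topology}, Springer Proc. Math. Stat. 346 (2021).
\bibitem{H} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.
\bibitem{K} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.
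\bibitem{LL} J. Le Rousseau, G. Lebeau, \emph{On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations}, ESAIM Control Optim. Calc. Var. 18 (2012), 712--747.
\bibitem{L1} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018), 221--239.
\bibitem{L2} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018), 241--262.
\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili, F. Nazarov, \emph{The sharp upper bound for the area of the nodal sets of Dirichlet Laplace eigenfunctions}, Geom. Funct. Anal. 31 (2021), 1219--1244.
\bibitem{M} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992), 343--361.
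\bibitem{O1} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, 2026, github.com/openai/math.
\bibitem{O2} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, 2026, github.com/openai/math.
\bibitem{P} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.
\bibitem{R} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in: Studies in partial differential equations, MAA Stud. Math. 23, 1982, 206--248.
\bibitem{RS} A. R\"uland, M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), no. 20, 6216--6234.
\bibitem{Y} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.
\bibitem{ZZ} J. Zhu, J. Zhuge, \emph{Nodal sets of Dirichlet eigenfunctions in quasiconvex Lipschitz domains}, arXiv:2303.02046.
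\end{thebibliography}

\end{document}
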